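\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The number of mod $p$ Galois representations]{On the number of mod $p$ Galois representations unramified outside $p$ and the rank of Hecke trace forms}
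\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80 (Primary); 11F33, 11F72 (Secondary)}
\keywords{Galois representations, Serre's conjecture, Hecke eigensystems, congruences, trace formula, Kloosterman sums}

\begin{abstract}
We show that, for any $\varepsilon>0$ and \emph{every} sufficiently large prime $p$, there are at least $p^{5/2-\varepsilon}$ odd irreducible two-dimensional mod $p$ Galois representations of $\Q$ unramified outside $p$.
The lower bound known before has order $p^2$, and the expected number is $p^3/48$.
The proof lifts the mod $p$ trace forms of the Hecke algebras, for all characters at once, to a single integer matrix with small entries.
Its rank is estimated by a fourth moment of twisted Kloosterman sums.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
This article concerns the quantitative side of Serre's modularity conjecture.
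For a prime $p$, let $R(p)$ be the number of isomorphism classes of continuous, odd, irreducible representations
$$\rho : \mathrm{Gal}(\overline{\Q}/\Q) \to \mathrm{GL}_2(\Fbar)$$
which are unramified at all primes other than $p$.

Khare proved in \cite{khare-level-one} that every such $\rho$ is a twist of the representation attached to an eigenform of level one and weight at most $p+1$. In particular, $R(p)$ is finite, and a dimension count gives
$$R(p) \leq p^3/48 + O(p^2).$$
The problem of finding the true size of $R(p)$ goes back to Serre and is discussed by Khare in \cite{khare-survey}. One expects that $R(p) \sim p^3/48$; in other words, two eigenforms of the same weight $k \leq p+1$ should rarely be congruent modulo a prime above $p$. The computations of Centeleghe \cite{centeleghe} for $p \leq 1999$ and those of Citro and Ghitza \cite{citro-ghitza} support this expectation.

Much less is known from below. Serre obtained a lower bound of order $p^2$; see the accounts in \cite{khare-survey} and \cite{centeleghe}. Since there are about $p/2$ weights and $p-1$ twists, such a bound amounts to a \emph{bounded} number of representations per weight. To our knowledge, it was not known that $R(p)/p^2$ tends to infinity. The difficulty is to rule out, for an individual prime $p$, that the eigenforms of each weight collapse into a few congruence classes.

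We rule this out, and we gain a factor $p^{1/2-\varepsilon}$.

\subsection{The statements}
\subsubsection{Main Theorem}
Let $p \geq 7$, and fix a prime $\fP$ above $p$ of the ring of algebraic integers in $\mathbb{C}$. We identify its residue field with $\Fbar$. For an eigenform $f$, let $\rhobar_f$ be the associated semisimple representation over $\Fbar$. For an even integer $k$ with $4 \leq k \leq p-1$, we put
$$\cE_k := \lbrace \rhobar_f : f \in M_k(\mathrm{SL}_2(\Z)) \textrm{ is an eigenform} \rbrace / \simeq .$$
Thus, $\#\cE_k$ is the number of mod $\fP$ systems of Hecke eigenvalues away from $p$ in level one and weight $k$.

\begin{thm}[Main Theorem] \label{thm:main}
Let $\varepsilon > 0$. The following statements hold for every sufficiently large prime $p$.
\begin{enumerate}
\item There are at least $p^{1-\varepsilon}$ even weights $k$ with $4 \leq k \leq p-1$ such that
$$\# \cE_k \geq p^{1/2-\varepsilon} .$$
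\item We have
$$R(p) \geq p^{5/2-\varepsilon} .$$
More precisely, at least $p^{5/2-\varepsilon}$ of the representations counted by $R(p)$ have projective image conjugate to $\mathrm{PSL}_2(\F_q)$ or $\mathrm{PGL}_2(\F_q)$ for some power $q$ of $p$.
\end{enumerate}
\end{thm}

The theorem is unconditional and involves no averaging over $p$. It does not reach the conjectured exponent $3$, and Remark \ref{rem:limit} explains where the method stops. We use Siegel's lower bound for class numbers, so we do not claim that ``sufficiently large'' is effective.

\subsubsection{A consequence for number fields}
Let $\mathcal{L}_p$ be the set of Galois extensions $L \subseteq \overline{\Q}$ of $\Q$ which are unramified at all primes other than $p$ and whose Galois group is $\mathrm{PSL}_2(\F_q)$ or $\mathrm{PGL}_2(\F_q)$ for some power $q = p^{f(L)}$ of $p$.

\begin{cor} \label{cor:fields}
For any $\varepsilon>0$ and every sufficiently large prime $p$,
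$$\sum_{L \in \mathcal{L}_p} f(L) \geq p^{3/2-\varepsilon} .$$
\end{cor}
\begin{proof}
Two representations in Theorem \ref{thm:main}.(2) with conjugate projectivizations differ by an $\Fbar^\times$-valued character unramified outside $p$, and there are $p-1$ such characters. Both $\mathrm{PSL}_2(\F_q)$ and $\mathrm{PGL}_2(\F_q)$ have automorphism group $\mathrm{PGL}_2(\F_q) \rtimes \mathrm{Gal}(\F_q/\F_p)$. Hence, a field $L$ is cut out by at most $f(L)$ conjugacy classes of these projectivizations.
\end{proof}

\subsection{The strategy, the reduction of proof, and the outline} \label{subsec:strategy}
The rank of the trace form of a Hecke algebra modulo $\fP$ is a lower bound for the number of its eigensystems modulo $\fP$. We apply this in weight two and level $p$, where the nebentypus plays the role of the weight.

Let $\cX$ be the set of non-trivial even Dirichlet characters mod $p$. Fix $0 < \delta \leq 1/20$ and put $M := p^{1/2-\delta}$. Let $\cM$ and $\cN$ be the sets of primes in $(M/4, M/2]$ and in $(M/2, M]$, respectively. For $\chi \in \cX$, consider the matrix
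$$\mathbf{T}(\chi) := \Big( \Tr \big( T_m T_n \mid S_2(\Gamma_1(p), \chi) \big) \Big)_{m \in \cM, \, n \in \cN},$$
and let $r(\chi)$ be the rank of its reduction modulo $\fP$.

\begin{thm} \label{thm:rank}
If $p$ is sufficiently large in terms of $\delta$, then
$$\sum_{\chi \in \cX} r(\chi) \geq p^{3/2 - 7\delta} .$$
\end{thm}

In $\S$\ref{sec:setup}, we fix the notation. In $\S$\ref{sec:galois}, we recall what is needed on mod $p$ modular Galois representations. This material reduces the Main Theorem to Theorem \ref{thm:rank} as follows.

\begin{proof}[Reduction of Theorem \ref{thm:main} to Theorem \ref{thm:rank}]
The characters with $r(\chi) < 2p^{1/2-8\delta}$ contribute at most $p^{3/2-8\delta}$ to the sum in Theorem \ref{thm:rank}, and $r(\chi) \leq p^{1/2}$ for every $\chi$. Therefore, $r(\chi) \geq 2p^{1/2-8\delta}$ for at least $\frac{1}{2}p^{1-7\delta}$ characters. By Proposition \ref{prop:rank-to-systems}, each of them provides a weight $k$ with $\#\cE_k \geq p^{1/2-8\delta}$, and a given weight is provided by at most two characters. We obtain at least $p^{1-8\delta}$ such weights. By Proposition \ref{prop:twists}, they yield at least
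$$\frac{p-1}{2} \cdot (p^{1-8\delta} - 120) \cdot p^{1/2-8\delta} - (p-1)^2 \geq p^{5/2 - 17\delta}$$
representations with large projective image. Both statements follow by taking $\delta \leq \varepsilon/17$.
\end{proof}

The rest of the article proves Theorem \ref{thm:rank} along the following lines:
$$
\begin{array}{c}
\bA \textrm{ correlates with } \bB, \\
\bB \textrm{ has a small fourth moment}
\end{array}
\ \Longrightarrow \
\rank_{\Q} \bA \textrm{ is large}
\ \Longrightarrow \
\rank_{\F_p} \bA \textrm{ is large}.
$$

In $\S$\ref{sec:lift}, we use the Eichler--Selberg trace formula to assemble all the $\mathbf{T}(\chi)$ into one integer matrix $\bA$.In $\S$\ref{sec:test}, we introduce a test matrix $\bB$ which is built from Kloosterman sums and involves no class numbers. We show that it correlates with $\bA$, and we bound the fourth moment of its singular values.

In $\S$\ref{sec:proof}, we deduce that $\bA$ has large rank over $\Q$. Since the columns of $\bA$ have length at most $p^{1-\delta}$, a positive proportion of this rank survives modulo $p$.

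In $\S$\ref{sec:example}, we illustrate the conventions for $p=13$.

Several ingredients have precedents. Discriminants of Hecke operators are the basic tool in the computations of \cite{centeleghe}. The bounding of the $p$-divisibility of a group determinant by its archimedean size is classical in the theory of cyclotomic fields; Carlitz \cite{carlitz} applied Hadamard's inequality to a determinant of Maillet type. A recent use of the same principle for modular symbols, on average over a Galois orbit of characters, is due to Pa\c{s}ol and \c{T}urca\c{s} \cite{pasol-turcas}. Opening up Kloosterman sums by an average over the nebentypus follows Iwaniec and Li \cite{iwaniec-li}. Individual Kloosterman matrices of square-root size are studied by Kowalski, Michel, and Sawin \cite{kms}, and through moments of singular values by Pascadi \cite{pascadi}. Because of the average over characters, our estimate is elementary and does not need their results.

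\begin{ques}
Is $R(p) = p^{3-o(1)}$ as $p$ runs over all primes?
\end{ques}

\section{Setup} \label{sec:setup}

\subsection{Conventions}
Throughout, $\delta$ is fixed and $p$ is sufficiently large. The symbol $o(1)$ refers to $p \to \infty$ and is uniform in all variables except $\delta$. We write $G := \F_p^\times$ and $e_p(x) := \exp(2\pi i x/p)$. Fractions inside $e_p(\cdot)$ or inside a congruence mod $p$ are computed in $\F_p$.

Let $\cP$ be the set of primes in $(\sqrt{p}/4, \sqrt{p}/2]$. By the prime number theorem,
\begin{equation} \label{eqn:sizes}
\#\cM = Mp^{o(1)}, \qquad \#\cN = Mp^{o(1)}, \qquad \#\cP = p^{1/2+o(1)} .
\end{equation}
For $m \in \cM$ and $n \in \cN$, the product $mn$ is square-free, it determines the pair $(m,n)$, and
\begin{equation} \label{eqn:mn}
M^2/2 < 4mn \leq 2M^2 < p .
\end{equation}

For complex matrices $X$ and $Y$ of the same size, we put
$$\langle X, Y \rangle := \sum_{i,j} X_{ij}\overline{Y_{ij}}, \qquad \Vert X \Vert := \langle X, X \rangle^{1/2} .$$

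\subsection{Class numbers}
For a positive integer $D \equiv 0, 3 \pmod{4}$, let $H(D)$ be the Hurwitz class number, so that $H(3) = 1/3$ and $H(4) = 1/2$. We set $H(D) := 0$ for $D<0$. Then $6H(D) \in \Z$. The class number formula and Siegel's theorem \cite{siegel} give
\begin{equation} \label{eqn:siegel}
D^{1/2-\eta} \ll_\eta H(D) \ll_\eta D^{1/2+\eta}
\end{equation}
for every $\eta>0$ and all positive $D \equiv 0,3 \pmod 4$.

\subsection{Matrices over the group ring} \label{subsec:circulant}
Let $c_{m,n} : G \to \mathbb{C}$ be functions indexed by $\cM \times \cN$. Form the matrix
$$\mathbf{C} := \big( c_{m,n}(x/y) \big)_{(m,x) \in \cM \times G, \ (n,y) \in \cN \times G},$$
and for each character $\chi$ of $G$ the block
$$\mathbf{C}(\chi) := \Big( \sum_{x \in G} \chi(x) c_{m,n}(x) \Big)_{m \in \cM, \, n \in \cN} .$$
Then $\mathbf{C}$ sends $v \otimes \chi^{-1}$ to $(\mathbf{C}(\chi)v) \otimes \chi^{-1}$. Hence, $\mathbf{C}$ is unitarily equivalent to $\bigoplus_\chi \mathbf{C}(\chi)$. Since $\#G$ is prime to $p$, the characters remain a basis modulo $\fP$. Thus, if all $c_{m,n}$ are integer-valued, then
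\begin{equation} \label{eqn:rank-blocks}
\rank_{\F_p} \mathbf{C} = \sum_{\chi} \rank \big( \mathbf{C}(\chi) \bmod \fP \big).
\end{equation}

\section{A brief review of mod $p$ modular Galois representations} \label{sec:galois}
This section supplies the two propositions used in the reduction in $\S$\ref{subsec:strategy}. We normalize $\rhobar_f$ so that an arithmetic Frobenius at a good prime $\ell \neq p$ has trace $a_\ell(f) \bmod \fP$. Let $\omega$ be the mod $p$ cyclotomic character, and let $\omega_2$ be a fundamental character of level two of an inertia group $I_p$ at $p$. Thus, $\omega_2$ has order $p^2-1$, and $\omega_2^{p+1} = \omega$ on $I_p$.

\subsection{From level $p$ to level one}
\begin{thm}[Serre; see {\cite[$\S$3]{ash-stevens}}] \label{thm:weights}
Let $f \in S_2(\Gamma_1(p), \chi)$ be a newform with $\chi \in \cX$. Let $j$ be the even integer with $2 \leq j \leq p-3$ such that $\chi(x) \equiv x^j \pmod{\fP}$ for all $x \in G$. Then
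$$\rhobar_f \in \cE_{j+2} \qquad \textrm{or} \qquad \rhobar_f \otimes \omega^{-j} \in \cE_{p+1-j} .$$
\end{thm}
The two alternatives correspond to the two Jordan--H\"{o}lder factors $\mathrm{Sym}^j$ and $\mathrm{Sym}^{p-1-j} \otimes \det^j$ of a mod $p$ principal series of $\mathrm{GL}_2(\F_p)$.

\begin{prop} \label{prop:rank-to-systems}
With $\chi$ and $j$ as above, $r(\chi) \leq \#\cE_{j+2} + \#\cE_{p+1-j}$.
\end{prop}
\begin{proof}
The space $S_2(\Gamma_1(p), \chi)$ has a basis of newforms $f$, so
$$\mathbf{T}(\chi) = \sum_f \big( a_m(f) a_n(f) \big)_{m,n} .$$
Each summand has rank at most one modulo $\fP$, and its reduction depends only on $\rhobar_f$. After collecting equal summands, we see that $r(\chi)$ is at most the number of distinct $\rhobar_f$. Now apply Theorem \ref{thm:weights}.
\end{proof}

\subsection{Twists and images}
\begin{thm}[Deligne, Fontaine; {\cite[Theorems 2.5 and 2.6]{edixhoven}}] \label{thm:inertia}
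If $\rho \in \cE_k$, then the semisimplification of $\rho\vert_{I_p}$ is
$$\omega^{k-1} \oplus 1 \qquad \textrm{or} \qquad \omega_2^{k-1} \oplus \omega_2^{p(k-1)} .$$
\end{thm}
For the Eisenstein series, this is clear since $\rho = \omega^{k-1} \oplus 1$.

\begin{prop} \label{prop:twists}
Suppose that $\#\cE_k \geq E$ for at least $W$ even weights $k$ with $4 \leq k \leq p-1$. Then at least
$$\frac{p-1}{2} \cdot (W-120) \cdot E - (p-1)^2$$
of the representations counted by $R(p)$ have projective image conjugate to $\mathrm{PSL}_2(\F_q)$ or $\mathrm{PGL}_2(\F_q)$ for some power $q$ of $p$.
\end{prop}
\begin{proof}
We discard the weights for which $60(k-1)$ is divisible by $p-1$ or by $p+1$. There are at most $120$ of them. For each remaining weight, the ratio of the two characters in Theorem \ref{thm:inertia} has order greater than $5$.

Consider the map
$$(k, \rho, i) \mapsto \sigma := \rho \otimes \omega^i,$$
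where $k$ is a remaining weight, $\rho \in \cE_k$, and $i \in \Z/(p-1)\Z$. We claim that its fibres have at most two elements. If the two inertial characters of $\sigma$ are powers of $\omega$, then one of them is $\omega^i$. Otherwise, one of them is $\omega_2^{k-1+i(p+1)}$, and this exponent determines first $k$ and then $i$. In either case, there are at most two choices of $i$. The choice of $i$ determines $\rho$, and $\det \rho$ determines $k$. This proves the claim.

Every $\sigma$ is odd, semisimple, and unramified outside $p$. A reducible $\sigma$ is a sum of two powers of $\omega$, so there are at most $(p-1)^2$ of these.

Let $\sigma$ be irreducible. By Dickson's classification \cite{dickson}, its projective image is either of the asserted form, or dihedral of order prime to $p$, or one of $A_4$, $S_4$, and $A_5$. In the latter cases, the projective image of $I_p$ is cyclic, and it has order greater than $5$ by our choice of $k$. This excludes $A_4$, $S_4$, and $A_5$. In the dihedral case, it forces $I_p$ to map into the cyclic subgroup of index two. The corresponding quadratic field would be unramified at every prime, which is impossible.
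\end{proof}

\section{The integral lift of the trace forms} \label{sec:lift}
In this section, we construct the matrix $\bA$ and bound its size.

\subsection{The trace formula}
We need the following special case of the Eichler--Selberg formula. The identity term is absent because $N$ is not a square, and the extra term in weight two is absent because $\chi$ is non-trivial.

\begin{thm}[Eichler, Selberg, Hijikata; {\cite[Theorem 2.2]{schoof-vlugt}}] \label{thm:trace}
Let $\chi \in \cX$, and let $N$ be a positive non-square integer with $4N<p$. Then
\begin{align*}
\Tr \big( T_N \mid S_2(\Gamma_1(p), \chi) \big) = & -\frac{1}{2} \sum_{t^2 < 4N} H(4N-t^2) \sum_{\substack{x \in G \\ x^2 - tx + N = 0}} \chi(x) \\
& - \sum_{d \mid N} \min(d, N/d) \chi(d) .
\end{align*}
\end{thm}

For such $N$ and for $x \in G$, let $t_N(x)$ be the integer determined by
$$t_N(x) \equiv x + N/x \pmod p, \qquad \vert t_N(x) \vert < p/2 .$$
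We put
\begin{equation} \label{eqn:h}
h_N(x) := 6H\big(4N - t_N(x)^2\big) + 6 \sum_{\substack{d \mid N \\ d \equiv \pm x \ (\mathrm{mod}\ p)}} \min(d, N/d) \in \Z .
\end{equation}
We refer to the two summands as the \textbf{elliptic term} and the \textbf{divisor term}. The function $h_N$ is even, and Theorem \ref{thm:trace} reads
\begin{equation} \label{eqn:trace-h}
\sum_{x \in G} \chi(x) h_N(x) = -12 \Tr \big( T_N \mid S_2(\Gamma_1(p), \chi) \big) \qquad (\chi \in \cX).
\end{equation}

\subsection{The matrix and its size}
\begin{defn}
The \textbf{trace matrix} is the integer matrix
$$\bA := \big( h_{mn}(x/y) \big)_{(m,x) \in \cM \times G, \ (n,y) \in \cN \times G} .$$
\end{defn}

\begin{prop} \label{prop:A} $ $
\begin{enumerate}
\item We have $\sum_{\chi \in \cX} r(\chi) \geq \rank_{\F_p} \bA - M$.
\item Every column of $\bA$ has Euclidean length at most $p^{1-\delta}$.
\item We have $\Vert \bA \Vert^2 \leq M^5 p^{1+o(1)}$.
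\end{enumerate}
\end{prop}
\begin{proof}
Since $T_mT_n = T_{mn}$, Equation (\ref{eqn:trace-h}) gives $\bA(\chi) = -12\, \mathbf{T}(\chi)$ for $\chi \in \cX$. The blocks for odd characters vanish, and the block for the trivial character has rank at most $M$. Thus, (1) follows from (\ref{eqn:rank-blocks}).

Let $N = mn$. The elliptic term vanishes unless $\vert t_N(x) \vert \leq 2M$, and each value of $t_N(x)$ is taken at most twice. Hence, this term is supported on $O(M)$ elements $x$, and it is at most $Mp^{o(1)}$ by (\ref{eqn:siegel}). The divisor term is supported on at most eight elements and is $O(M)$. Therefore,
$$\sum_{x \in G} h_{mn}(x)^2 \leq M^3 p^{o(1)} .$$
After summing over $m$, we find that every column has squared length at most $M^4p^{o(1)} = p^{2-4\delta+o(1)}$. This proves (2). Since there are at most $Mp$ columns, it also proves (3).
\end{proof}

\section{The test matrix and its fourth moment} \label{sec:test}
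The elliptic term of $h_N$ is concentrated on those $x$ for which $x+N/x$ is small modulo $p$. We detect this condition by additive characters whose frequencies are primes.

\begin{defn}
For $N \in \F_p$ and $x \in G$, put
$$\varphi_N(x) := \sum_{a \in \cP} e_p \big( a(x + N/x) \big).$$
The \textbf{test matrix} is
$$\bB := \big( \varphi_{mn}(x/y) \big)_{(m,x) \in \cM \times G, \ (n,y) \in \cN \times G} .$$
\end{defn}

\subsection{Correlation with the trace matrix}
\begin{prop} \label{prop:correlation}
We have $\mathrm{Re} \langle \bA, \bB \rangle \geq M^4 p^{3/2 - o(1)}$.
\end{prop}
\begin{proof}
By definition,
\begin{equation} \label{eqn:correlation}
\mathrm{Re} \langle \bA, \bB \rangle = (p-1) \sum_{m \in \cM} \sum_{n \in \cN} \sum_{x \in G} h_{mn}(x) \cdot \mathrm{Re}\, \varphi_{mn}(x).
\end{equation}
The divisor terms contribute $O(\#\cM \cdot \#\cN \cdot \#\cP \cdot M)$ to the triple sum.

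If the elliptic term at $x$ is non-zero, then $\vert a t_{mn}(x)/p \vert \leq p^{-\delta} \leq 1/6$ for all $a \in \cP$. Hence, $\mathrm{Re}\, \varphi_{mn}(x) \geq \#\cP/2$. In particular, all the elliptic contributions are non-negative, and it suffices to exhibit many large ones.

Consider the subsets
$$\mathcal{U} := \lbrace 4mn : m \in \cM, n \in \cN \rbrace, \qquad \mathcal{V} := \lbrace t^2 : 1 \leq t \leq M/2 \rbrace$$
of $\F_p$. By (\ref{eqn:mn}), the listed elements of each set are distinct. The Legendre symbol satisfies
$$\sum_{u \in \F_p} \left( \frac{(v-u)(v'-u)}{p} \right) = -1 \qquad (v \neq v').$$
Thus, the Cauchy--Schwarz inequality in $u$ gives Vinogradov's bound
$$\Big\vert \sum_{u \in \mathcal{U}} \sum_{v \in \mathcal{V}} \left( \frac{v-u}{p} \right) \Big\vert \leq \big( p \cdot \#\mathcal{U} \cdot \#\mathcal{V} \big)^{1/2} .$$
Here $\#\mathcal{U} \cdot \#\mathcal{V} = M^3p^{o(1)} \geq p^{5/4}$, and $M^2/4 < 4mn - t^2 < p$ for all these triples $(m,n,t)$. It follows that $t^2-4mn$ is a non-zero square modulo $p$ for at least one third of the triples.

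For each such triple, the polynomial $x^2 - tx + mn$ has a root $x \in G$. Then $t_{mn}(x) = t$, and the elliptic term at $x$ is at least $Mp^{-o(1)}$ by (\ref{eqn:siegel}). Therefore, the elliptic terms contribute at least
$$\#\cM \cdot \#\cN \cdot \#\cP \cdot M^2p^{-o(1)}$$
to the triple sum in (\ref{eqn:correlation}). This dominates the divisor terms, and (\ref{eqn:sizes}) completes the proof.
\end{proof}

\subsection{Two counting lemmas}
The first lemma is the reason for restricting the frequencies to primes.

\begin{lem} \label{lem:ratio}
Let $z \in G$. The congruence $a' \equiv za \pmod p$ has $\#\cP$ solutions $(a,a') \in \cP^2$ if $z=1$, and at most one solution if $z \neq 1$.
\end{lem}
\begin{proof}
The case $z=1$ is clear. Let $z \neq 1$, and let $(a_1,a_1')$ and $(a_2,a_2')$ be solutions. The integers $a_1a_2'$ and $a_2a_1'$ are congruent modulo $p$ and lie in $(0,p)$, so they are equal. Since $a_1 \neq a_1'$, unique factorization gives $a_1 = a_2$ and $a_1' = a_2'$.
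\end{proof}

Put $U := \lfloor \sqrt{p}/4 \rfloor$. Every element of $\cP$ is a prime greater than $U$, so it is coprime to every integer $b$ with $0 < \vert b \vert < U$.

\begin{lem} \label{lem:count}
Let $Z$ be the number of tuples
$$a_1, a_1', a_2, a_2' \in \cP, \qquad b_1, b_2, c \in \Z \cap (-U, U), \qquad b_1b_2 \neq 0,$$
satisfying the two congruences
\begin{align}
a_1a_1'/b_1 & \equiv a_2a_2'/b_2 \pmod p, \label{eqn:I} \\
a_1^2/b_1 - a_2^2/b_2 & \equiv c \pmod p. \label{eqn:II}
\end{align}
Then $Z \leq p^{3/2+o(1)}$.
\end{lem}
\begin{proof}
Suppose first that $a_1b_2 \equiv a_2b_1 \pmod p$. Both sides have absolute value less than $p/8$, so they are equal. Since $a_1 \nmid b_1$, we obtain $a_1 = a_2$ and $b_1 = b_2$. Then $a_1' = a_2'$ and $c = 0$. There are $O(p^{3/2})$ such tuples.

For all the other tuples, Lemma \ref{lem:ratio} and (\ref{eqn:I}) show that $(a_1', a_2')$ is determined by $(a_1,a_2,b_1,b_2)$. It therefore suffices to count the solutions $(a_1,a_2,b_1,b_2,c)$ of (\ref{eqn:II}). By exchanging the indices and the sign of $c$, we may assume that $\vert b_2 \vert \leq \vert b_1 \vert$.

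Fix $b_1$ and $b_2$, and put $\beta_i := b_i/\gcd(b_1,b_2)$. Multiplying (\ref{eqn:II}) by $\beta_1b_2 = b_1\beta_2$, we obtain
\begin{equation} \label{eqn:integral}
a_1^2 \beta_2 - (a_2^2 + cb_2) \beta_1 = \kappa p
\end{equation}
for some $\kappa \in \Z$. The left side has absolute value less than $p \vert \beta_1 \vert$, so there are at most $2\vert \beta_1 \vert$ choices of $\kappa$.

A unit modulo a positive integer $d \leq p$ has at most $p^{o(1)}$ square roots. Once $\kappa$ is fixed, (\ref{eqn:integral}) determines $a_1^2$ modulo $\beta_1$, since $\beta_1$ and $\beta_2$ are coprime. As $a_1$ is coprime to $\beta_1$ and $\vert \beta_1 \vert < \sqrt{p}$, this leaves at most $p^{1/2+o(1)}/\vert \beta_1 \vert$ choices of $a_1$.

Once $a_1$ is also fixed, (\ref{eqn:integral}) determines the integer $a_2^2 + cb_2$, and hence $a_2^2$ modulo $b_2$. This leaves at most $p^{1/2+o(1)}/\vert b_2 \vert$ choices of $a_2$, and then $c$ is determined.

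Thus, the pair $(b_1,b_2)$ contributes at most $p^{1+o(1)}/\vert b_2 \vert$ solutions. Summing over $b_1$ and $b_2$, we obtain the result.
\end{proof}

\subsection{The fourth moment}
\begin{prop} \label{prop:fourth}
We have $\Vert \bB \bB^* \Vert^2 \leq p^{11/2+o(1)}$.
\end{prop}
\begin{proof}
By $\S$\ref{subsec:circulant},
$$\Vert \bB\bB^* \Vert^2 = \sum_\chi \Vert \bB(\chi)\bB(\chi)^* \Vert^2,$$
where $\chi$ runs over all characters of $G$. The $(m,n)$-entry of $\bB(\chi)$ is $K_\chi(mn)$, where
$$K_\chi(N) := \sum_{a \in \cP} \sum_{x \in G} \chi(x) e_p(ax + aN/x)$$
is a sum of twisted Kloosterman sums.

\medskip\noindent
\emph{Step 1: smoothing.}
We use the Fej\'{e}r kernel
$$w(n) := \Big\vert \frac{1}{U} \sum_{u=1}^{U} e_p(un) \Big\vert^2 = \sum_{\vert b \vert < U} w_b \, e_p(bn), \qquad w_b := \frac{U - \vert b \vert}{U^2} .$$
It is non-negative on $\F_p$, and $w(n) \geq 1/4$ for $1 \leq n \leq M$ because $UM/p \leq 1/6$. Also, $0 < w_b \leq w_0 = 1/U$ and $\sum_b w_b = 1$. For $\xi \in \F_p$, we have
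\begin{equation} \label{eqn:fejer}
\sum_{n \in \F_p} w(n) e_p(n\xi) =
\begin{cases}
p w_b & \textrm{if } \xi \equiv b \pmod p \textrm{ with } \vert b \vert < U, \\
0 & \textrm{otherwise.}
\end{cases}
\end{equation}
Let $C_\chi$ be the matrix indexed by $\cM \times \cM$ with entries
$$C_\chi(m,m') := \sum_{n \in \F_p} w(n) K_\chi(mn) \overline{K_\chi(m'n)} .$$
Then $0 \leq \bB(\chi)\bB(\chi)^* \leq 4C_\chi$ as Hermitian forms. If $0 \leq X \leq Y$, then $\Tr X^2 \leq \Tr XY \leq \Tr Y^2$. Hence,
\begin{equation} \label{eqn:majorant}
\Vert \bB\bB^* \Vert^2 \leq 16 \sum_{m,m' \in \cM} \sum_\chi \vert C_\chi(m,m') \vert^2 .
\end{equation}

\medskip\noindent
\emph{Step 2: opening the Kloosterman sums.}
Expand $K_\chi(mn)$ with variables $(a,x)$ and $K_\chi(m'n)$ with variables $(a',y)$, and substitute $x = zy$. With
$$\alpha := am/z - a'm' \in \F_p, \qquad \beta := az - a' \in \F_p,$$
the general term of $K_\chi(mn) \overline{K_\chi(m'n)}$ becomes $\chi(z) e_p(\beta y) e_p(n\alpha/y)$. By (\ref{eqn:fejer}), we obtain
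$$C_\chi(m,m') = p \sum_{z \in G} \chi(z) \, \gamma_{m,m'}(z),$$
where
$$\gamma_{m,m'}(z) := \sum_{a,a' \in \cP} \ \sum_{\vert b \vert < U} w_b \sum_{\substack{y \in G \\ by = \alpha}} e_p(\beta y) .$$
Orthogonality of characters turns (\ref{eqn:majorant}) into
\begin{equation} \label{eqn:parseval}
\Vert \bB\bB^* \Vert^2 \leq 16 p^3 \sum_{m,m' \in \cM} \sum_{z \in G} \vert \gamma_{m,m'}(z) \vert^2 .
\end{equation}

We evaluate the sum over $b$ and $y$. If $\alpha \neq 0$, it is $\sum_{b \neq 0} w_b e_p(\alpha\beta/b)$. If $\alpha = 0$, it is $w_0(p \cdot \mathbf{1}_{\beta=0} - 1)$. Since $\sum_{b \neq 0} w_b = 1-w_0$, in both cases it equals
$$\sum_{0 < \vert b \vert < U} w_b \, e_p(\alpha\beta/b) + \frac{p}{U} \cdot \mathbf{1}_{\alpha=\beta=0} - \mathbf{1}_{\alpha=0} .$$
Furthermore,
$$\alpha\beta = ma^2 + m'a'^2 - (m/z + m'z) aa' .$$
It follows that
\begin{equation} \label{eqn:three-terms}
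\gamma_{m,m'}(z) = \Phi(m,m', m/z+m'z) + \frac{p}{U} \nu_1(m,m',z) - \nu_2(m,m',z).
\end{equation}
Here $\nu_1$ counts the pairs $(a,a') \in \cP^2$ with $\alpha=\beta=0$, $\nu_2$ counts those with $\alpha=0$, and
$$\Phi(m,m',s) := \sum_{a,a' \in \cP} \ \sum_{0 < \vert b \vert < U} w_b \, e_p \left( \frac{ma^2 + m'a'^2 - s aa'}{b} \right) .$$
By (\ref{eqn:parseval}), it remains to show that each of the three terms in (\ref{eqn:three-terms}) has square sum at most $p^{5/2+o(1)}$ over $(m,m',z) \in \cM \times \cM \times G$. We use $\#\cM, \#\cP \leq \sqrt{p}$ freely.

\medskip\noindent
\emph{Step 3: the degenerate terms.}
The condition $\alpha = 0$ means that $a' \equiv (m/(m'z)) a \pmod p$. By Lemma \ref{lem:ratio}, we have $\nu_2 = \#\cP$ if $z = m/m'$, and $\nu_2 \leq 1$ otherwise. Hence,
$$\sum_{m,m',z} \nu_2^2 \leq (\#\cM)^2 \big( (\#\cP)^2 + p \big) \leq 2p^2 .$$

The conditions $\alpha = \beta = 0$ mean that $a' \equiv za$ and $a^2m \equiv a'^2m' \pmod p$. For $z=1$, we get $\nu_1 = \#\cP \cdot \mathbf{1}_{m=m'}$. For $z \neq 1$, Lemma \ref{lem:ratio} gives $\nu_1 \leq 1$. Moreover, $(m,m',a)$ determines $a'$ up to sign modulo $p$, so it determines $a'$ and $z$. Hence,
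$$\frac{p^2}{U^2} \sum_{m,m',z} \nu_1^2 \leq \frac{p^2}{U^2} \big( \#\cM \cdot (\#\cP)^2 + (\#\cM)^2 \cdot \#\cP \big) \ll p^{5/2} .$$

\medskip\noindent
\emph{Step 4: the main term.}
The map $z \mapsto m/z + m'z$ is at most two-to-one, and $4w(m) \geq 1$ on $\cM$. Thus, for each $m' \in \cM$,
$$\sum_{m \in \cM} \sum_{z \in G} \vert \Phi(m,m',m/z+m'z) \vert^2 \leq 8 \sum_{m \in \F_p} w(m) \sum_{s \in \F_p} \vert \Phi(m,m',s) \vert^2 .$$
We expand the square with variables $(a_1,a_1',b_1)$ and $(a_2,a_2',b_2)$. The sum over $s$ equals $p$ if (\ref{eqn:I}) holds and vanishes otherwise. By (\ref{eqn:fejer}), the sum over $m$ equals $pw_c$ if (\ref{eqn:II}) holds for some $\vert c \vert < U$ and vanishes otherwise. The factor involving $m'$ has absolute value one. Therefore, by Lemma \ref{lem:count}, the right side is at most
$$8p^2U^{-3} Z \leq p^{2+o(1)} .$$
The sum over $m' \in \cM$ is then at most $p^{5/2+o(1)}$, as required.
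\end{proof}

\section{From characteristic zero to characteristic $p$} \label{sec:proof}

\subsection{Two inequalities for ranks}
Both lemmas are standard, and we include their short proofs.

\begin{lem} \label{lem:holder}
If $X$ and $Y$ are complex matrices of the same size, then
$$\vert \langle X, Y \rangle \vert^4 \leq \rank X \cdot \Vert X \Vert^4 \cdot \Vert YY^* \Vert^2 .$$
\end{lem}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto the column space of $X$. Then $\Vert \Pi \Vert^2 = \rank X$. Two applications of the Cauchy--Schwarz inequality give
$$\vert \langle X, Y \rangle \vert^2 = \vert \langle X, \Pi Y \rangle \vert^2 \leq \Vert X \Vert^2 \Tr(\Pi YY^*) \leq \Vert X \Vert^2 \cdot \Vert \Pi \Vert \cdot \Vert YY^* \Vert . \qedhere$$
\end{proof}

\begin{lem} \label{lem:hadamard}
Let $X$ be an integer matrix whose columns have Euclidean length at most $p^{1-\delta}$. Then $\rank_{\F_p} X \geq \delta \cdot \rank_{\Q} X$.
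\end{lem}
\begin{proof}
Let $r = \rank_\Q X$ and $r_p = \rank_{\F_p} X$. Choose a non-singular $r \times r$ submatrix $X_0$. Its rank modulo $p$ is at most $r_p$, so its Smith normal form shows that $p^{r-r_p}$ divides $\det X_0$. By Hadamard's inequality, $0 < \vert \det X_0 \vert \leq p^{(1-\delta)r}$. Hence, $r - r_p \leq (1-\delta)r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}[Proof of Theorems \ref{thm:rank} and \ref{thm:main}]
We apply Lemma \ref{lem:holder} to $\bA$ and $\bB$. By Propositions \ref{prop:correlation}, \ref{prop:A}.(3), and \ref{prop:fourth},
$$\rank_{\Q} \bA \geq \frac{(M^4p^{3/2})^4}{(M^5p)^2 \cdot p^{11/2}} \cdot p^{-o(1)} = M^6 p^{-3/2-o(1)} = p^{3/2 - 6\delta - o(1)} .$$
By Proposition \ref{prop:A}.(2), Lemma \ref{lem:hadamard} applies to $\bA$. Together with Proposition \ref{prop:A}.(1), it gives
$$\sum_{\chi \in \cX} r(\chi) \geq \delta \cdot p^{3/2-6\delta-o(1)} - M \geq p^{3/2-7\delta}$$
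for all sufficiently large $p$. This is Theorem \ref{thm:rank}, and Theorem \ref{thm:main} follows by the reduction in $\S$\ref{subsec:strategy}.
\end{proof}

\begin{rem} \label{rem:limit}
The matrix $\bA$ has $Mp^{1+o(1)}$ rows. Thus, as $\delta \to 0$, our lower bound for its rank has the best possible exponent. On the other hand, the bound for the length of its columns is $M^2p^{o(1)}$, and Lemma \ref{lem:hadamard} gives nothing once this exceeds $p$. This restricts us to $M < p^{1/2}$. An exponent larger than $5/2$ therefore requires a different way of passing from $\Q$ to $\F_p$.
\end{rem}

\section{An example} \label{sec:example}
We compute both sides of (\ref{eqn:trace-h}) for $p = 13$ and $N=2$. For $x = 1, \dots, 6$, the values of $t_2(x)$ are $3, 3, -5, -2, -5, 2$. Since $6H(4) = 3$, we obtain the following table.
\begin{center}
\begin{tabular}{c|cccccc}
$x$ & $\pm 1$ & $\pm 2$ & $\pm 3$ & $\pm 4$ & $\pm 5$ & $\pm 6$ \\ \hline
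$h_2(x)$ & $6$ & $6$ & $0$ & $3$ & $0$ & $3$
\end{tabular}
\end{center}
Let $\chi \in \cX$ and put $\zeta := \chi(2)$, a sixth root of unity different from $1$. As $6 \equiv 2^5 \pmod{13}$, Equation (\ref{eqn:trace-h}) becomes
$$\Tr \big( T_2 \mid S_2(\Gamma_1(13), \chi) \big) = -1 - \zeta - \frac{\zeta^2 + \zeta^5}{2} .$$
The right side vanishes if $\zeta$ has order $2$ or $3$, and the space is indeed zero in these cases. It equals $-1-\zeta$ if $\zeta$ has order $6$, in agreement with the newforms $q - (1+\zeta)q^2 + \cdots$ on the genus two curve $X_1(13)$.

\end{document}
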